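# The spectrum of an arbitrary matrix under i.i.d. noise of arbitrary size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic eigenvalue distribution of $A+\sigma N^{-1/2}X$, where $X$ has i.i.d. centered entries of unit variance. If the entry law has no atoms, nothing is assumed about $A=A_N$ or $\sigma=\sigma_N>0$. If it has atoms, we need only $\|A\|+\sigma\le e^{o(N)}$, and this is sharp. With four moments and a mild additional hypothesis, we prove a local law with error $O(\log N)$ in every disc of the plane, with no bulk, edge or stability assumption. The results answer the questions of Feldheim, Paquette and Zeitouni on general Jordan forms, non-Gaussian noise and matrices not in Jordan form. The proof exposes the rows of $X$ in an adaptively chosen order.

## 1. Introduction

Let $\xi$ be a real or complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. Let $X$ be an $N\times N$ matrix of independent copies of $\xi$. For a deterministic $A\in\mathbb C^{N\times N}$ and $\sigma>0$, put
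$$Y=A+\sigma N^{-1/2}X,\qquad \mu_Y=\frac1N\sum_{j=1}^N\delta_{\lambda_j(Y)}.$$

Feldheim, Paquette and Zeitouni [FPZ] found the limit of $\mu_Y$ when $A$ is in Jordan form, $\xi$ is Gaussian and $\sigma=N^{1/2-\gamma}$ with $\gamma>1/2$. They assumed $o(N)$ Jordan blocks and, for $\gamma\le1$, a geometric condition on the blocks. They asked whether these assumptions can be removed, and what happens for non-Gaussian noise and for matrices not in Jordan form. They identified the main obstacle to general noise as the lack of a lower bound on $|\det(W+X)|$ for an unrestricted matrix $W$.

### Previous results

*Noise of constant size.* Tao, Vu and Krishnapur [TVK] proved universality of $\mu_Y$ for $\sigma=1$ and $\|A\|_{HS}^2=O(N)$.

*Vanishing Gaussian noise.* Śniady [S] obtained the Brown measure as the limit when $\sigma\to0$ slowly enough. Guionnet, Wood and Zeitouni [GWZ] allowed polynomial decay under regularity assumptions. Basak, Paquette and Zeitouni [BPZ1, Theorem 2.1] gave a deterministic equivalent of the log-determinant for bounded $A$ and polynomially small complex Gaussian noise, using unitary invariance.

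*Vanishing general noise.* Wood [W] proved universality under a stability hypothesis on $A$, and [BPZ2] treats banded Toeplitz matrices. Vogel and Zeitouni [VZ] treat general noise of polynomial size when only $o(N/\log N)$ singular values of $A-z$ lie below a cutoff above the noise level. This excludes the basic example of [FPZ], with $N/\log N$ blocks of size $\log N$.

*Local laws.* For $A=0$, the local circular law holds with error $N^\varepsilon$ under subexponential tails [BYY, Y]. A version with logarithmic losses holds under $4+\delta$ moments [GNT]. Finer results are known under stronger moment assumptions for $A=0$ (for example [CEK]), and for bounded $A$ with $\sigma=1$ at regular edge points [CCEJ].

*Second moments.* Han and Song [HS] recently compared the log-determinant with the logarithm of its second moment, with error $o(N)$. They allow general variance profiles. Their shift is diagonal, and their entry law satisfies a Dini condition that excludes atoms.

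### Results

Define
$$U(z)=\frac12\max_{t\ge0}\Big\{\frac1N\log\det\big((A-z)(A-z)^*+t\big)-\frac t{\sigma^2}\Big\},\qquad \nu=\nu_{A,\sigma}=\frac1{2\pi}\Delta U.$$
We show in Section 4 that $\nu$ is a probability measure. It is the Brown measure of $A+\sigma c$ for a free circular element $c$ [Z], but we do not use this fact. For $A=0$ and $\sigma=1$ it is the circular law.

Write $\alpha_N\approx\beta_N$ if $\int f\,d(\alpha_N-\beta_N)\to0$ in probability for every $f\in C_c(\mathbb C)$.

**Theorem 1 (global law).** *Let $A_N$ and $\sigma_N>0$ be arbitrary. If $\xi$ has an atom, assume that $\log(1+\|A_N\|+\sigma_N)=o(N)$. Then*
$$\mu_Y\approx\nu_{A_N,\sigma_N}.$$
*Conversely, for every $\xi$ with an atom and every $c>0$, there are $A_N,\sigma_N$ with $\|A_N\|+\sigma_N=O(e^{cN})$ such that $\mu_Y\approx\beta_N$ fails for every deterministic sequence $\beta_N$.*

No lower bound on $\sigma_N$ is required, even for Bernoulli noise.

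For a disc $B$ of radius $r$, let $4B$ be the concentric disc of radius $4r$, and set
$$\operatorname{Err}(B)=\sup\Big\{\Big|\sum_j f(\lambda_j(Y))-N\!\int f\,d\nu\Big|:\ f\in C_c^2(B),\ |\Delta f|\le r^{-2}\Big\}.$$
Put $\omega_n=\mathbb E\min(|\xi|^2,|\xi|^4/n)$, so that $\omega_1/n\le\omega_n\to0$. Define
$$\mathcal E_N=\log N\quad\text{if }\mathbb E|\xi|^4<\infty,\qquad \mathcal E_N=\log^2N+\sum_{n\le N}\omega_n\quad\text{otherwise}.$$
In both cases $\mathcal E_N=o(N)$.

Throughout, $N\ge N_0$. The constants $N_0,C,c$ depend only on the law of $\xi$ and on the parameters $\varepsilon,\theta,\kappa$ where these occur. In Theorems 2–4 they do not depend on $A$, $\sigma$, $B$ or $W$.

**Theorem 2 (all scales).** *For every $\varepsilon>0$, all $A,\sigma$, and every disc $B$ of radius $r$, with probability at least $1-\varepsilon$,*
$$\operatorname{Err}(B)\le\varepsilon N\nu(4B)+C(\mathcal E_N+\Lambda).$$
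*Here $\Lambda=0$ if $\xi$ has no atoms, and $\Lambda=\log\big(1+(\|A\|+\sigma)/r\big)$ otherwise.*

Let $\mathcal L(s)=\sup_w\mathbb P(|\xi-w|\le s)$. As $s\downarrow0$, this decreases to the largest mass of an atom of $\xi$, which is less than $1$. Call $\xi$ *Hölder* if $\mathcal L(s)=O(s^\alpha)$ for some $\alpha>0$. A bounded density on $\mathbb R$ or $\mathbb C$ suffices.

**Theorem 3 (local law with logarithmic error).** *Let $\mathbb E|\xi|^4<\infty$ and $\kappa\ge1$. Assume that $\xi$ is Hölder or that $\|A\|\le N^\kappa\sigma$. Then for every disc $B$ and every $t>0$,*
$$\mathbb P\big(\operatorname{Err}(B)>t\log N\big)\le Ce^{-ct}+CN^{-\kappa}.$$

These theorems rest on a determinant estimate of the kind requested in [FPZ]. For a deterministic matrix $W$, put
$$\Phi(W)=\int_0^\infty e^{-t}\det(WW^*+t)\,dt,\qquad \Theta(W)=\log\frac{|\det(W+X)|^2}{\Phi(W)}.$$

**Theorem 4 (determinants).**

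*(a) If $\xi$ has no atoms, then for every $\varepsilon>0$ and every $W$, $\ \mathbb P(|\Theta(W)|>C\mathcal E_N)\le\varepsilon$.*

*(b) Let $\mathbb E|\xi|^4<\infty$ and $\kappa\ge1$. If $\xi$ is Hölder or $\|W\|\le N^\kappa$, then $\mathbb P(|\Theta(W)|>t\log N)\le Ce^{-ct}+CN^{-\kappa}$ for all $t>0$.*

The order $\log N$ in Theorem 4 is optimal. For complex Gaussian entries, $|\det X|^2$ is a product of independent Gamma variables with parameters $1,\dots,N$, so $\Theta(0)/\log N\to-1/2$ in probability.

For vanishing noise the rule is simple: raise every singular value of $A-z$ that is below $\sigma$ to $\sigma$. We write $s_j$ for singular values.

**Corollary 5.** *Let $\sup_N\|A_N\|<\infty$, let $\sigma_N\to0$ at any rate, and let $\xi$ be arbitrary. Put*
$$V_N(z)=\frac1N\sum_j\log\max\big(s_j(A_N-z),\sigma_N\big).$$

*(a) $\mu_Y$ converges weakly in probability to a compactly supported probability measure $\mu$ if and only if $V_N\to\int\log|\cdot-w|\,d\mu(w)$ in $L^1_{\rm loc}$.*

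*(b) Suppose that $\log(\|S_N\|\|S_N^{-1}\|)=o(\min(N,\log\sigma_N^{-1}))$, and let $Y'=S_NA_NS_N^{-1}+\sigma_NN^{-1/2}X$. Then $\mu_{Y'}\approx\mu_Y$.*

*(c) If $A_N$ is in Jordan form, with blocks of sizes $b_i$ and eigenvalues $c_i$, then*
$$\mu_Y\approx\sum_i\frac{b_i}N\operatorname{Unif}\big\{z:|z-c_i|=\sigma_N^{1/b_i}\big\}.$$

For $\sigma_N=N^{1/2-\gamma}$, part (c) is the theorem of [FPZ] for general noise, with both assumptions on the blocks removed. Part (a) gives an exact criterion for convergence to the Brown measure in the setting of [S, GWZ]. We make no claim about microscopic correlation functions.

### Method

We have $\Phi(W)=\mathbb E|\det(W+X)|^2$, and revealing the rows one at a time gives a martingale starting from this value. The new observation is Lemma 7. When $n$ rows remain, one of them enters the martingale through a quadratic form of relative norm at most $1/n$, whatever $W$ and the revealed rows are. Revealing that row lowers the logarithm by about $1/n$ on average, for a total of order $\log N$.

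Comparison with the second moment is also the starting point of [HS], whose proof uses fourth moments and concentration. The formula for $\Phi$ is known; see for example [HSW]. Tracking conditional expectations of determinants is in the spirit of [MSS]. The distinction between sparse and spread normal vectors in Section 5 goes back to Komlós.

Besides standard probability inequalities and potential theory, we use two published results.

**Kolmogorov–Rogozin inequality** [E]. For real $Z$, let $Q(Z,s)=\sup_a\mathbb P(|Z-a|\le s)$. For independent real $Z_j$ and $0<s_j\le s$,
$$Q\Big(\sum_j Z_j,s\Big)\le Cs\Big(\sum_j s_j^2\big(1-Q(Z_j,s_j)\big)\Big)^{-1/2}.$$

**Tao–Vu** [TV, Theorem 2.1]. For all $a,b>0$ there are $a'$ and $C$ such that $\|W\|\le N^b$ implies $\mathbb P(s_{\min}(W+X)\le N^{-a'})\le CN^{-a}$.

The second result is used only for non-Hölder $\xi$ in Theorems 3 and 4(b).

## 2. Adaptive exposure of rows

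Fix $W$. Let $w_j$, $x_j$ and $y_j=w_j+x_j$ be the rows of $W$, $X$ and $W+X$. For a set $I\subset[N]$ of unexposed rows, put
$$F(I)=\mathbb E\big[\,|\det(W+X)|^2\ \big|\ x_j,\ j\notin I\,\big].$$
Let $m_j=w_j$ for $j\in I$, and $m_j=y_j$ for $j\notin I$. For $J\subset I$, let $G(J)$ be the Gram determinant of $(m_j)_{j\notin J}$; the empty determinant is $1$. Let $\Gamma$ be the Gram matrix of all the $m_j$, and let $P_I$ be the coordinate projection onto $I$.

**Lemma 6.** $\displaystyle F(I)=\sum_{J\subset I}|J|!\,G(J)=\int_0^\infty e^{-t}\det(\Gamma+tP_I)\,dt.$

*Proof.* By multilinearity, $\det(W+X)=\sum_{J\subset I}T_J$, where $T_J$ is the determinant with rows $x_j$ for $j\in J$ and $m_j$ otherwise. The rows $x_j$ are independent and centered, so the $T_J$ are conditionally orthogonal.

Adjoining a vector to a family multiplies its Gram determinant by the squared distance from that vector to the span. Moreover $\mathbb E\operatorname{dist}(x_j,V)^2=N-\dim V$ for a fixed subspace $V$. Adjoining the $x_j$, $j\in J$, one at a time gives $\mathbb E|T_J|^2=|J|!\,G(J)$. The integral formula follows from $\det(\Gamma+tP_I)=\sum_{J\subset I}t^{|J|}G(J)$. ∎

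In particular $F([N])=\Phi(W)>0$, and
$$\mathbb E e^{\Theta(W)}=1.\tag{1}$$

For $i\in I$, let $H_i(y)$ be the value of $F(I\setminus\{i\})$ when $y_i=y$. Put
$$h_i=\sum_{J:\ i\in J\subset I}(|J|-1)!\,G(J).$$

**Lemma 7.** *$H_i$ is a Hermitian form with $0\le H_i(y)\le h_i\|y\|^2$, and $\sum_{i\in I}h_i\le F(I)$.*

*Proof.* Let $V_J=\operatorname{span}(m_j:j\notin J)$. By Lemma 6,
$$H_i(y)=\sum_{J:\ i\in J\subset I}(|J|-1)!\,G(J)\operatorname{dist}(y,V_J)^2.$$
This proves the first claim. Each nonempty $J$ occurs in exactly $|J|$ of the sums $h_i$. Hence $\sum_ih_i=\sum_{J\ne\emptyset}|J|!\,G(J)\le F(I)$. ∎

Start with $I_N=[N]$. Given $I_n$ and the rows outside it, choose $i_n\in I_n$ minimizing $h_i$, breaking ties by index. Reveal $x_{i_n}$ and put $I_{n-1}=I_n\setminus\{i_n\}$. The choice depends only on rows already revealed. Therefore the unexposed rows remain i.i.d. given the past, and the event $\{i_n=i\}$ is determined by the rows other than row $i$.

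Put $F_n=F(I_n)$ and $q_n=F_{n-1}/F_n$, with $q_n=1$ if $F_n=0$. The sequence $F_N,\dots,F_0$ is a nonnegative martingale ending at $|\det(W+X)|^2$. Thus, almost surely,
$$\Theta(W)=\sum_{n=1}^N\log q_n.\tag{2}$$
By Lemma 7, $h_{i_n}\le F_n/n$. Conditionally on the past, we can therefore write
$$q_n=\|b+Mx\|^2,\qquad \|b\|^2+\|M\|_{HS}^2=1,\qquad \|M\|^2\le1/n,\tag{3}$$
where $x=(\xi_1,\dots,\xi_N)$ consists of independent copies of $\xi$. The middle identity says that $q_n$ has conditional mean $1$.

We also need a deterministic lower bound on $q_n$. Let $d_i$ be the distance from $y_i$ to the span of all the other rows of $W+X$.

**Lemma 8.** *If $L\ge\max(N,\|X\|)$, then $q_n\ge\min(1,d_{i_n}^2)/(20L^4)$.*

*Proof.* Write $I=I_n$, $i=i_n$ and $I'=I\setminus\{i\}$. We may assume $d_i>0$ and $F_n>0$, so that $h_i>0$.

For $t>0$, consider the vectors $(m_j,\sqrt t\,e_j)$, $j\in I'$, and $(m_j,0)$, $j\notin I$, in $\mathbb C^{2N}$. Their Gram determinant is
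$$p(t)=\sum_{J\subset I'}t^{|J|}G(J\cup\{i\}),$$
which is nondecreasing in $t$. Let $d(t)$ be the distance from $(y_i,0)$ to their span. By the definition of $h_i$ and Lemma 6,
$$h_i=\int_0^\infty e^{-t}p(t)\,dt,\qquad H_i(y_i)=\int_0^\infty e^{-t}p(t)\,d(t)^2\,dt.$$
For any coefficients $(c_j)_{j\ne i}$,
$$d_i\le\Big\|y_i-\sum_{j\ne i}c_jm_j\Big\|+L\Big(\sum_{j\in I'}|c_j|^2\Big)^{1/2}.$$
Cauchy–Schwarz gives $d(t)^2\ge d_i^2/(1+L^2)$ for $t\ge1$. Monotonicity gives $\int_1^\infty e^{-t}p(t)\,dt\ge h_i/e$. Hence
$$F_{n-1}=H_i(y_i)\ge\frac{h_id_i^2}{2eL^2}.$$
On the other hand,
$$F_n=H_i(w_i)+\operatorname{tr}H_i\le2H_i(y_i)+2H_i(x_i)+Nh_i\le2F_{n-1}+3L^2h_i.$$
So $1/q_n\le2+6eL^4/d_i^2$, which implies the claim. ∎

## 3. Estimates for one step

Write $u\cdot x=\sum_ju_j\xi_j$.

**Lemma 9.** *Let $w\in\mathbb C$ and $0<s\le1$.*

*(a) If at least $k$ coordinates of $u$ have modulus at least $s$, then $\mathbb P(|u\cdot x-w|\le s)\le C/\sqrt k$.*

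*(b) If $\|u\|=1$, then $\mathbb P(|u\cdot x-w|\le s^2)\le\mathcal L(s)+Cs$.*

*Proof.* Choose $\rho\in(0,1]$ with $\mathcal L(2\rho)<1$, and put $p=(1+\mathcal L(2\rho))/2$. For $|\zeta|=1$, the real or the imaginary part of $\zeta\xi$ satisfies $Q(\cdot,\rho)\le p$. Otherwise $\zeta\xi$ would lie in a square of side $2\rho$ with probability greater than $\mathcal L(2\rho)$.

Put $s_j=\rho\min(|u_j|,s)$. For each $u_j\ne0$, the real or the imaginary part of $u_j\xi_j$ then satisfies $Q(\cdot,s_j)\le p$. One of these two classes of indices carries at least half of $\sum s_j^2$. Applying the Kolmogorov–Rogozin inequality to the corresponding part of $u\cdot x$ gives
$$\mathbb P(|u\cdot x-w|\le s)\le Cs\Big(\sum_j\min(|u_j|,s)^2\Big)^{-1/2}.$$
This proves (a), and it proves (b) when all $|u_j|\le s$. If some $|u_j|>s$, conditioning on the other coordinates bounds the probability in (b) by $\mathcal L(s)$. ∎

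**Lemma 10.** *Let $1\le n\le N$, and let $q=\|b+Mx\|^2$ with $b,M$ as in (3).*

*(a) $\mathbb E[1/\max(q,\frac12)]\le1+C\omega_n$.*

*(b) $\mathbb P(q<\frac12)\le C/n$. If $\mathbb E|\xi|^4<\infty$, then $\mathbb P(q<\frac12)\le C/n^2$.*

*(c) $\mathbb P(q\le N^{-4})\le p_n$, where $(p_n)$ is a summable sequence depending only on the law of $\xi$.*

*Proof.* Put $R=M^*M$ and $\beta=b^*M$. Then $\operatorname{tr}R\le1$, $\|R\|_{HS}^2\le1/n$ and $\|\beta\|^2\le1/n$. Write $q-1=S+T$, where
$$S=\sum_jR_{jj}(|\xi_j|^2-1),\qquad T=2\operatorname{Re}\sum_l\xi_l\Big(\beta_l+\sum_{j<l}R_{jl}\bar\xi_j\Big).$$
For martingale differences $g_l$ and $p\in\{2,4\}$, the Burkholder and Minkowski inequalities give $\|\sum g_l\|_p^2\le C\sum\|g_l\|_p^2$. Applying this to the outer and inner sums in $T$ yields
$$\mathbb ET^2\le C/n,\qquad\text{and}\qquad\mathbb ET^4\le C/n^2\ \text{ if }\mathbb E|\xi|^4<\infty.\tag{4}$$

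(a) Let $\varphi(s)=\min(|s|,s^2)$. For all $q\ge0$,
$$1/\max(q,\tfrac12)\le1-(q-1)+2\varphi(q-1).$$
Split each $|\xi_j|^2$ according to whether it is at most $n$, and center the two parts. This gives $S=S'+S''$ with $\mathbb ES'^2\le\omega_n$ and $\mathbb E|S''|\le2\omega_n$. Since $\varphi(q-1)\le9(S'^2+|S''|+T^2)$ and $\mathbb Eq=1$, part (a) follows from (4) and $\omega_n\ge\omega_1/n$.

(b) Choose a constant $\ell$ with $\mathbb E\min(|\xi|^2,\ell)\ge7/8$. Hoeffding's inequality for $\sum_jR_{jj}\min(|\xi_j|^2,\ell)$ gives $\mathbb P(S\le-1/4)\le e^{-cn}$. Bound $\mathbb P(|T|\ge1/4)$ using (4).

(c) *Case 1: $\|M\|_{HS}^2\ge1/2$.* Projecting the columns of $M$ off a subspace of dimension less than $n/4$ leaves squared Hilbert–Schmidt norm at least $1/4$. We can therefore choose columns $j_1,\dots,j_k$, with $k=\lceil n/4\rceil$, each at distance at least $1/(2\sqrt N)$ from the span of the earlier ones.

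Orthonormalize these columns in order. The component of $b+Mx$ along the $l$-th resulting vector does not involve $\xi_{j_1},\dots,\xi_{j_{l-1}}$. Its coefficient of $\xi_{j_l}$ has modulus at least $1/(2\sqrt N)$. Condition on the unselected coordinates and reveal $\xi_{j_k},\dots,\xi_{j_1}$ in turn. For $N\ge N_0$ this gives
$$\mathbb P(q\le N^{-4})\le\mathcal L(2N^{-3/2})^k\le e^{-cn}.$$

*Case 2: $\|b\|^2\ge1/2$.* Put $u=b^*M/\|b\|$, so that $\|u\|^2\le1/n$. Order the coordinates so that $|u_j|$ is nonincreasing; then $|u_j|^2\le1/(nj)$. Projecting onto $b$ shows that $q\le N^{-4}$ implies the event
$$\mathcal A=\big\{\big|\|b\|+u\cdot x\big|\le N^{-2}\big\}.$$
On $\mathcal A$ we have $|u\cdot x|\ge1/2$. We cover $\mathcal A$ by three events.

- *All $|u_j\xi_j|\le1/6$.* The first partial sum of modulus at least $1/6$ has modulus at most $1/3$. The remaining sum must then have modulus at least $1/6$. Kolmogorov's maximal inequality and Chebyshev's inequality bound the probability by $(36/n)^2$.
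- *Some $j$ with $|u_j|<N^{-2}$ has $|u_j\xi_j|>1/6$.* This has probability at most $36N^{-3}\le36n^{-3}$.
- *Some $j$ with $|u_j|\ge N^{-2}$ has $|u_j\xi_j|>1/6$.* Given $\xi_j,\dots,\xi_N$, Lemma 9(a) bounds the probability of $\mathcal A$ by $C/\sqrt j$; for $j=1$ this is trivial. The total contribution is at most $C\sum_{j\ge1}j^{-1/2}\,\mathbb P(36|\xi|^2>nj)$.

The last expression is summable in $n$, because $\sum_{n\ge1}\mathbb P(36|\xi|^2>nj)\le36/j$. ∎

Define
$$Z=\sum_{n=1}^N\log\max(q_n,\tfrac12),\qquad K=\#\{n:q_n<\tfrac12\}.$$
By (2),
$$\Theta(W)=Z+\sum_{n=1}^N\log\min(2q_n,1),\tag{5}$$
and only $K$ terms of the last sum are nonzero. Applying Lemma 10 conditionally at each step gives, uniformly in $W$,
$$\mathbb Ee^{-Z}\le e^{C\mathcal E_N},\qquad(\log N)\,\mathbb EK\le C\mathcal E_N.\tag{6}$$
If $\mathbb E|\xi|^4<\infty$, it also gives, for $s\ge0$,
$$\mathbb Ee^{sK}\le\prod_n(1+Ce^s/n^2)\le\exp(Ce^s).\tag{7}$$

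## 4. From determinants to eigenvalues

The expression maximized in the definition of $U$ has $t$-derivative
$$\frac1N\sum_j\frac1{s_j(A-z)^2+t}-\frac1{\sigma^2}.$$
So the maximum is attained in $[0,\sigma^2]$, and $U$ is continuous. By Cauchy–Binet, $\det((A-z)(A-z)^*+t)$ is a sum of squared moduli of polynomials in $z$, so its logarithm is subharmonic. Hence $U$ is subharmonic.

For $|z|\ge\|A\|+\sigma$ the maximum is at $t=0$, and $U(z)=N^{-1}\log|\det(A-z)|$. It follows that $\nu$ is a probability measure supported in $\{|z|\le\|A\|+\sigma\}$, with logarithmic potential $U$.

Put
$$\delta=\sigma/\sqrt N,\qquad W_z=(A-z)/\delta,\qquad D(z)=\log|\det(Y-z)|^2-2NU(z).$$
Let $\Psi(W)=\max_{t\ge0}e^{-t}\det(WW^*+t)$. Then $e^{2NU(z)}=\delta^{2N}\Psi(W_z)$.

Write $\det(WW^*+t)=\sum_kc_kt^k$, where $c_k\ge0$. This polynomial is increasing, so integrating from the maximizer to infinity gives $\Psi\le\Phi$. Conversely, $c_0\le\Psi$, and for $k\ge1$,
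$$k!\,c_k\le e\sqrt k\,k^ke^{-k}c_k\le e\sqrt k\,\Psi.$$
Thus $\Phi\le4N^{3/2}\Psi$, and
$$\Theta(W_z)\le D(z)\le\Theta(W_z)+\log(4N^{3/2}).\tag{8}$$
Together with (1), this gives
$$\mathbb ED(z)^+\le C\log N.\tag{9}$$

Theorems 2 and 3 are invariant under a common rescaling of $A$, $\sigma$ and $B$. In their proofs we therefore take **$B$ to have radius $1$**. Since $\Delta D=4\pi N(\mu_Y-\nu)$,
$$\operatorname{Err}(B)\le\frac1{4\pi}\int_B|D|.\tag{10}$$
The next lemma lets us discard a small set of values of $z$.

**Lemma 11.** *Suppose that $T\ge0$ and that $D\ge-T$ on at least half of the area of $B$. Then, with an absolute constant $C$,*
$$\|D\|_{L^2(B)}\le CH,\qquad\text{where}\quad H=N\nu(4B)+T+\int_{4B}D^+.$$

*Proof.* Let $g(z)=2N\int_{4B}\log|z-w|\,d\nu(w)$. Minkowski's inequality gives $\|g\|_{L^2(4B)}\le CH$. The function $h=D+g$ is subharmonic on $4B$. By Chebyshev's inequality for $g$, some $z_0\in B$ has $h(z_0)\ge-CH$.

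The disc $B'$ of radius $3$ about $z_0$ satisfies $2B\subset B'\subset4B$. By the sub-mean inequality,
$$\int_{2B}|h|\le2\int_{B'}h^+-9\pi h(z_0)\le CH.$$
Testing $\Delta h$ against a fixed cutoff shows that its mass on $\frac32B$ is at most $CH$. The logarithmic potential of the restriction of $\Delta h/2\pi$ to $\frac32B$ therefore has $L^2(2B)$ norm at most $CH$. Subtracting this potential from $h$ leaves a harmonic function on $\frac32B$ with $L^1$ norm at most $CH$. That function is bounded by $CH$ on $B$. ∎

## 5. Finite variance

**Proposition 12.** *Let $\theta>0$.*

*(a) If $\xi$ has no atoms, then $\mathbb P(|\Theta(W)|>C\mathcal E_N)\le\theta$ for every $W$.*

*(b) For any $\xi$, if $z$ is uniform in $B$ and independent of $X$, then*
$$\mathbb P\Big(|\Theta(W_z)|>C\big(\mathcal E_N+\log(1+\|A\|+\sigma)\big)\Big)\le\theta.$$

*Proof.* It suffices to bound the probabilities by a fixed multiple of $\theta$. The upper tails follow from (1).

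Choose $m$ with $\sum_{n>m}p_n\le\theta$. By (6), Lemma 10(c) and $\mathbb E\|X\|_{HS}^2=N^2$, outside an event of probability at most $4\theta$,
$$\|X\|\le N^2,\qquad Z\ge-C\mathcal E_N,\qquad K\log N\le C\mathcal E_N,\qquad q_n\ge N^{-4}\ \text{ for all }n>m.$$
On this event, (5) and Lemma 8 give
$$\Theta\ge-C\mathcal E_N+2\sum_{n\le m}\log\min(1,d_{i_n}).\tag{11}$$
It remains to bound these $m$ distances.

For each $i$, choose a unit vector $v_i$ with $y_j\cdot v_i=0$ for all $j\ne i$, as a measurable function of those rows. Then
$$d_i\ge|y_i\cdot v_i|=\|(W+X)v_i\|.\tag{12}$$
Neither $v_i$ nor the event $\{i_n=i\}$ depends on $x_i$. By conditioning on the other rows and summing over $i$, we may apply Lemma 9 to $y_{i_n}\cdot v_{i_n}$.

(a) Lemma 9(b) gives $\mathbb P(d_{i_n}\le N^{-2})\le\mathcal L(1/N)+C/N$, which tends to $0$. A union bound over $n\le m$ and (11) finish the proof.

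(b) Choose a constant $k$ for which the bound in Lemma 9(a) is at most $\theta/m$. Put
$$L=2N^2(1+\|A\|+\sigma),\qquad\tau=N^{-k^2}L^{-k},\qquad\eta=\frac{\tau}{4L\sqrt N}.$$
Call a unit vector *spread* if at least $k$ of its coordinates have modulus at least $\eta$. By Lemma 9(a), with probability at least $1-\theta$, we have $d_{i_n}\ge\eta$ for every $n\le m$ for which $v_{i_n}$ is spread.

For the other vectors we use the randomness of $z$. The $k\times k$ principal submatrices of $Y$ have at most $k\binom Nk\le N^k$ eigenvalues in total. With probability at least $1-N^{-k}$, the point $z$ is at distance at least $N^{-k}$ from all of them. Assume this, and assume $\|X\|\le N^2$. We claim that every unit vector $v$ that is not spread satisfies
$$\|(Y-z)v\|\ge\tau/4.\tag{13}$$

This is clear if $|z|\ge\|Y\|+1$. Otherwise $\|Y-z\|\le L$. Let $S$ index the $k$ largest coordinates of $v$. Then $\|v_{S^c}\|\le\sqrt N\eta$ and $\|v_S\|\ge1/2$. Also
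$$s_{\min}(Y_{SS}-z)\ge\frac{|\det(Y_{SS}-z)|}{L^{k-1}}\ge\tau.$$
Hence $\|(Y-z)v\|\ge\tau/2-L\sqrt N\eta=\tau/4$, which proves (13).

Now $W_z+X=(Y-z)/\delta$ and $\delta\le L$. So (12) and (13) give $d_{i_n}\ge\eta$ also when $v_{i_n}$ is not spread. Finally,
$$\log(1/\eta)\le C\big(\log N+\log(1+\|A\|+\sigma)\big),$$
and (11) proves (b). ∎

Part (a) is Theorem 4(a).

**Proof of Theorem 2.** Let $\theta\le1/4$. By Proposition 12 and (8), there is $T=C_\theta(\mathcal E_N+\Lambda)$ such that the set $\{z\in B:|D(z)|>T\}$ has expected area at most $\pi\theta$. With probability at least $1-\sqrt\theta$, its area is at most $\pi\sqrt\theta$. By (9), with probability at least $1-\theta$, we also have $\int_{4B}D^+\le C\theta^{-1}\log N$.

On these two events, Cauchy–Schwarz and Lemma 11 give
$$\int_B|D|\le\pi T+C\theta^{1/4}\big(N\nu(4B)+T+\theta^{-1}\log N\big),$$
where $C$ is absolute. Choose $\theta$ small in terms of $\varepsilon$ and use (10). ∎

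**Proof of the first assertion of Theorem 1.** Given $f\in C_c^2(\mathbb C)$, apply Theorem 2 to a fixed disc containing its support. Since $\mathcal E_N+\Lambda=o(N)$ and $\varepsilon$ is arbitrary, $\int f\,d(\mu_Y-\nu)\to0$ in probability. Uniform approximation extends this to $C_c(\mathbb C)$. ∎

## 6. Four moments: Theorems 3 and 4(b)

Put $a=3\kappa+2$. Let $W$ be as in Theorem 4(b), or let $W=W_z$ under the hypotheses of Theorem 3. We claim that, for some constant $a'$, the event
$$\mathcal G(W)=\Big\{\|X\|\le N^{a+1},\ \min_id_i\ge N^{-a'}\Big\}$$
has probability at least $1-CN^{-a}$.

The norm bound follows from Markov's inequality. If $\xi$ is Hölder, the distance bound follows from (12), Lemma 9(b) and a union bound over $i$. If $\|W\|\le N^{a+3}$, it follows from the Tao–Vu theorem, because $d_i\ge s_{\min}(W+X)$.

In the only remaining case, $W=W_z$ with $\|A/\delta\|\le N^{\kappa+1/2}$ and $\|W_z\|>N^{a+3}$. Then $|z|/\delta\ge3N^{a+1}$, so $s_{\min}(W_z+X)\ge1$ whenever $\|X\|\le N^{a+1}$. This proves the claim.

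On $\mathcal G(W)$, Lemma 8 gives $q_n\ge N^{-C_1}$ for all $n$. By (5), $\Theta\ge Z-C_1K\log N$ on this event. Put $s=1/(4\log N)$. Cauchy–Schwarz, Jensen's inequality, (6) and (7) give
$$\mathbb E\big[e^{-s\Theta};\mathcal G(W)\big]\le(\mathbb Ee^{-Z})^s\,(\mathbb Ee^{C_1K/2})^{1/2}\le C.$$
Also $\mathbb Ee^{s\Theta}\le1$ by (1). Therefore
$$\mathbb E\big[e^{s|\Theta(W)|};\mathcal G(W)\big]\le C.\tag{14}$$
Markov's inequality now proves Theorem 4(b).

For Theorem 3, let $S$ be the set of $z\in B$ for which $\mathcal G(W_z)$ fails, and put
$$\Xi=\frac1\pi\int_{B\setminus S}|D|.$$
By (8), (14) and Jensen's inequality, $\mathbb Ee^{s\Xi}\le C$. By Markov's inequality and (9), with probability at least $1-CN^{-\kappa}$,
$$\operatorname{area}(S)\le\pi N^{-2\kappa-2},\qquad\int_{4B}D^+\le N^{\kappa+1}.$$
On this event $|D|\le4\Xi$ on at least half of $B$. Cauchy–Schwarz and Lemma 11 then give
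$$\int_B|D|\le\pi\Xi+CN^{-\kappa-1}\big(N+\Xi+N^{\kappa+1}\big)\le C(\Xi+1).$$
Theorem 3 follows from (10) and the exponential moment of $\Xi$. ∎

## 7. Vanishing noise: proof of Corollary 5

We first compare $U$ with $V=N^{-1}\sum_j\log\max(s_j,\sigma)$, where $s_j=s_j(A-z)$ and $A$ is arbitrary. Put
$$\widetilde V=\frac1{2N}\sum_j\log(s_j^2+\sigma^2),\qquad g=\frac1N\sum_j\frac{\sigma^2}{s_j^2+\sigma^2}\in(0,1].$$
Then $V\le\widetilde V\le V+g$ and $U\le\widetilde V$. For $0<\theta\le1$, take $t=\theta\sigma^2$ in the definition of $U$ and use $\log(1+x)\le x$. This gives $2U\ge2\widetilde V-g/\theta-\theta$. With $\theta=\sqrt g$ we obtain
$$|U-V|\le\sqrt g\le\big(\rho(z,\sqrt\sigma)+\sigma\big)^{1/2},\tag{15}$$
where $\rho(z,s)$ is the fraction of singular values of $A-z$ that are at most $s$.

For $s<1$,
$$N\rho(z,s)\log(1/s)\le\sum_j\log^+s_j-\log|\det(A-z)|.$$
For the bounded matrices $A_N$ and a compact set $\Omega$, integration gives
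$$\int_\Omega\rho(z,s)\,d^2z\le\frac{C_\Omega}{\log(1/s)},\tag{16}$$
where $C_\Omega$ depends only on $\Omega$ and $\sup_N\|A_N\|$. By (15) and (16), $U_N-V_N\to0$ in $L^1_{\rm loc}$.

**(a)** The measures $\nu_{A_N,\sigma_N}$ have uniformly bounded supports. For such measures, weak convergence is equivalent to $L^1_{\rm loc}$ convergence of the logarithmic potentials. Apply Theorem 1.

**(b)** Let $\chi=\|S_N\|\|S_N^{-1}\|$, and use primes for quantities attached to $S_NA_NS_N^{-1}$. Then $s_j/\chi\le s_j'\le\chi s_j$ and $\prod s_j'=\prod s_j$. Away from the eigenvalues,
$$V_N=\frac1N\sum_j\log s_j+\frac1N\sum_j\log^+(\sigma/s_j).$$
Consequently, using also (15),
$$|V_N'-V_N|\le\rho(z,\chi\sigma)\log\chi,\qquad|U_N'-V_N'|\le\big(\rho(z,\chi\sqrt\sigma)+\sigma\big)^{1/2}.$$
Both bounds tend to zero in $L^1_{\rm loc}$ by (16). Hence $U_N'-U_N\to0$ in $L^1_{\rm loc}$. Theorem 1 applies to both sequences because $\log\chi=o(N)$.

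**(c)** Let $J$ be the nilpotent Jordan block of size $b$. The uniform measure on $\{|w|=\sigma^{1/b}\}$ has potential $b^{-1}\log\max(|w|^b,\sigma)$. It therefore suffices to show that $\sup_bb^{-1}\int_{\mathbb C}e_b\to0$ as $\sigma\to0$, where
$$e_b(w)=\Big|\sum_j\log\max(s_j(J-w),\sigma)-\log\max(|w|^b,\sigma)\Big|.$$

Assume $\sigma\le1/2$. For $|w|\ge1+\sigma$, all singular values are at least $\sigma$, and $e_b=0$. On the annulus $\big||w|-1\big|<\sigma$, both terms lie between $-b\log2$ and $b\log3$. So the annulus contributes $O(b\sigma)$.

Now let $0<|w|\le1-\sigma$. Since $J$ is a rank-one perturbation of a unitary matrix, only the smallest singular value $s$ of $J-w$ can be below $\sigma$. The identity $(J-w)^{-1}=-\sum_{k<b}w^{-k-1}J^k$ gives
$$(1-|w|)|w|^b\le s\le|w|^b.$$
Hence
$$e_b(w)=\log^+(\sigma/s)-\log^+(\sigma/|w|^b)\le\log\frac1{1-|w|},$$
and $e_b(w)=0$ unless $(1-|w|)|w|^b<\sigma$. The integral over this region is thus bounded uniformly in $b$. By dominated convergence it tends to zero for each fixed $b$. After division by $b$, the convergence is uniform in $b$. ∎

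## 8. Sharpness: the second assertion of Theorem 1

Let $a$ be an atom of $\xi$, and put $L=e^{cN}$. Let $J$ be the $N\times N$ matrix with ones on the superdiagonal, and let $T=\operatorname{diag}(L,1,\dots,1,L^{-1})$. Take
$$\delta=\sigma/\sqrt N=L^{-3/2},\qquad A=TJT^{-1}-\delta a\,e_Ne_1^*.$$
Then $\|A\|+\sigma=O(L)$. Conjugation by $T^{-1}$ multiplies the $(N,1)$ entry by $L^2$ and every other entry by at most $L$. Hence
$$T^{-1}YT=M+E,\qquad M=J+\beta e_Ne_1^*,\qquad\beta=L^{1/2}(X_{N1}-a),$$
where $\|E\|\le N^2L^{-1/2}$ with probability tending to one.

With probability bounded away from zero, $X_{N1}=a$ and this bound on $E$ holds. Then every eigenvalue of $Y$ has modulus at most $1+o(1)$.

Also with probability bounded away from zero, $|X_{N1}-a|\ge\rho$ for some fixed $\rho>0$, and the bound on $E$ holds. Then $M^N=\beta I$ and $\|M^{-1}\|\le1$. For $|z|\le e^{c/4}$ and large $N$,
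$$\|(M-z)^{-1}\|=\Big\|(1-z^N/\beta)^{-1}\sum_{k<N}z^kM^{-k-1}\Big\|\le2NL^{1/4}.$$
So $\|E\|\,\|(M-z)^{-1}\|<1$, and $Y$ has no eigenvalue in $\{|z|\le e^{c/4}\}$.

Choose a continuous $f$ that equals $1$ on $\{|z|\le e^{c/8}\}$ and is supported in $\{|z|\le e^{c/4}\}$. Then $\int f\,d\mu_Y$ takes each of the values $0$ and $1$ with probability bounded away from zero. No deterministic sequence can approximate it in probability. ∎
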